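\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathbf{M}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}

\title{Relative isoperimetry and the Harnack inequality on stable hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract.} We prove a relative isoperimetric inequality on intrinsic balls of immersed constant mean curvature hypersurfaces that are stable under volume-preserving variations, possibly with free boundary in a convex domain. It holds in every dimension and requires no area bound. Under an intrinsic area bound it yields the Neumann--Sobolev and Harnack inequalities of Bombieri--Giusti \cite{BG72}, with optimal dependence on that bound. This establishes, for such hypersurfaces, the quantitative connectivity predicted by Jerison \cite{Jer19}, and extends to immersions the inequalities of Z.~Wang \cite{Wan24} for stable minimal embeddings.

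\section{Introduction}

Let $\Omega\subset\R^{n+1}$, $n\geq2$, be a smooth convex open set, possibly all of $\R^{n+1}$. Let $\Sigma^n\overset{i}{\hookrightarrow}\overline\Omega$ be a smooth two-sided immersion with second fundamental form $A$ and constant mean curvature $H={\rm tr}\,A$, which may vanish. We assume neither completeness nor injectivity. If $\partial\Sigma\neq\emptyset$, we require $\Sigma$ to meet $\partial\Omega$ orthogonally along $\partial\Sigma$, so that its outward conormal $\n$ is the outward normal of $\Omega$. We call $\Sigma$ \textit{weakly stable} if
\begin{equation}\label{eq:stab}
\int_\Sigma|A|^2\varphi^2\leq\int_\Sigma|\nabla\varphi|^2\qquad\mbox{for all compactly supported Lipschitz $\varphi$ with }\int_\Sigma\varphi=0.
\end{equation}
Here $\varphi$ need not vanish on $\partial\Sigma$. By convexity of $\Omega$, \eqref{eq:stab} holds whenever $\Sigma$ is stable under volume-preserving variations \cite{SZ99}. In particular it holds for stable minimal hypersurfaces, for which the constraint on $\varphi$ is absent.

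We write $B_R=B_R(p)$ for intrinsic balls, $\M_R(p):=R^{-n}|B_R(p)|$ for the intrinsic area density, and $\B_R(z)$ for Euclidean balls. The perimeter of $E\subset\Sigma$ in $U\setminus\partial\Sigma$ is denoted $P(E;U)$. Given $\alpha\in(0,1]$, we say that $B_R$ is \textit{$\alpha$-admissible} if it has compact closure in $\Sigma$,
$$|H|R\leq\alpha/2,\qquad\mbox{and}\qquad\e\cdot\n\geq\alpha\ \mbox{ on }\partial\Sigma\cap B_R\ \mbox{ for some unit vector }\e.$$
The last condition is empty when $\partial\Sigma=\emptyset$. If $\B_a(z)\subset\Omega\subset\B_b(z)$, it holds for every $R\leq a/2$ with $\alpha=a/(2b)$ and $\e$ parallel to $p-z$.

The main theorem says that weakly stable hypersurfaces have no necks, whatever their dimension and area:

\begin{theorem}\label{thm:iso}
Let $\Sigma$ be weakly stable and let $B_R$ be $\alpha$-admissible. Then every measurable $E\subset\Sigma$ satisfies
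\begin{equation}\label{eq:iso}
\min\big\{|E\cap B_{R/2}|,\ |B_{R/2}\setminus E|,\ R^n\big\}^{\frac{n-1}{n}}\leq C(n,\alpha)\,P(E;B_R).
\end{equation}
\end{theorem}

\begin{remark}
Taking $E$ to be an end and sending $R\to\infty$ recovers the theorem of Cao--Shen--Zhu \cite{CSZ97} that complete stable minimal hypersurfaces in $\R^{n+1}$ have one end. The catenoid shows that weak stability cannot be relaxed to Morse index one.
\end{remark}

Bombieri and Giusti \cite{BG72} proved Neumann--Sobolev and Harnack inequalities on area-minimising boundaries, and it is natural to ask whether stability is enough. For minimal hypersurfaces with $n\geq7$ this was recorded as unknown in \cite[Section 4]{Wic14}. Jerison \cite[Section 5]{Jer19} predicted that volume-preserving stability in a convex domain should already give quantitative connectivity of this kind. Theorem \ref{thm:iso} leads to an affirmative answer:

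\begin{theorem}\label{thm:BG}
Let $\Sigma$ be weakly stable, let $B_R(p)$ be $\alpha$-admissible, and suppose $\M_R(p)\leq\Lambda$, where $\Lambda\geq1$. There is $C=C(n,\alpha)$ such that every Lipschitz function $f$ satisfies
\begin{equation}\label{eq:NS}
\inf_{a\in\R}\|f-a\|_{L^{n/(n-1)}(B_{R/2})}\leq C\Lambda^{\frac{n-1}{n}}\int_{B_R}|\nabla f|,
\end{equation}
and every positive harmonic function $u$ on $B_R$ with $\partial_\n u=0$ on $\partial\Sigma\cap B_R$ satisfies
\begin{equation}\label{eq:harnack}
\sup_{B_{R/2}}u\leq e^{C\Lambda}\inf_{B_{R/2}}u.
\end{equation}
\end{theorem}

For $n\geq8$, the term $R^n$ in \eqref{eq:iso} cannot be omitted, and the dependence on $\Lambda$ in \eqref{eq:NS} and \eqref{eq:harnack} is optimal up to the value of $C$; see Remark \ref{rmk:sharp}.

The closest earlier results are the following.
\begin{itemize}
\item For area-minimising boundaries, the analogues of \eqref{eq:NS} and \eqref{eq:harnack} on extrinsic balls are in \cite{BG72}.
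\item Under volume-preserving stability in a strictly convex domain, Sternberg--Zumbrun \cite{SZ99} proved that the hypersurface is connected.
\item For stable minimal immersions with $n\leq6$, the interior inequalities follow from curvature estimates. For $n=6$ see \cite{Flo26} under intrinsic area bounds and \cite{HLW26} without them.
\item In all dimensions, Z.~Wang \cite[Section 3]{Wan24} proved both inequalities for \textit{embedded} stable minimal hypersurfaces with extrinsic area bounds, and noted a variant for bounded index. His constants come from a compactness argument, based on \cite{SS81} and a multiplicity one theorem (see also \cite[Appendix C]{LW22}).
\end{itemize}
Multiplicity one fails for stable immersions \cite{EM24}, and compactness arguments of this kind need an area bound. Our proof of Theorem \ref{thm:iso} uses neither, and its constants are effective.

For embeddings, we also obtain a two-point version of the chord-arc estimate of Florit-Simon \cite{Flo26}:

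\begin{theorem}\label{thm:chordarc}
Let $\Sigma^n\overset{i}{\hookrightarrow}\R^{n+1}$ be an injective, two-sided, stable minimal immersion without boundary. Suppose that $B_R(p)$ has compact closure and $\M_R(p)\leq\Lambda$. Then, for some $C=C(n,\Lambda)$,
$$d_\Sigma(x,y)\leq C|x-y|\qquad\mbox{for all }x,y\in B_{R/C}(p).$$
\end{theorem}

Finally, a small singular set can be allowed:

\begin{theorem}\label{thm:sing}
Let $n\geq5$. Replace compactness of $\overline{B_R}$ by the following assumption: $|B_R|<\infty$, and there are a compact set $S\subset\R^{n+1}$ with $\HH^{n-4}(S)=0$ and a number $K$ such that
\begin{enumerate}
\item $\{x\in\overline{B_R}:{\rm dist}(i(x),S)\geq\tau\}$ is compact for every $\tau>0$;
\item $|B_R\cap i^{-1}(\B_s(z))|\leq Ks^n$ for all $z\in S$ and $s>0$.
\end{enumerate}
Then \eqref{eq:iso} and \eqref{eq:NS} still hold, and so does \eqref{eq:harnack} for bounded $u$. The constants do not depend on $S$ or $K$.
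\end{theorem}
This covers the regular parts of area-minimising boundaries and of the stable hypersurfaces of \cite{SS81}, whose singular sets have dimension at most $n-7$.

\begin{remark}
Let $\Sigma$ be a complete, connected, stable minimal immersion in $\R^{n+1}$ with bounded intrinsic area density. Applying \eqref{eq:harnack} to $u-\inf u$ shows that positive harmonic functions on $\Sigma$ are constant. By Lemma \ref{lem:mon}, $\Sigma$ is volume doubling, so \eqref{eq:NS} and \cite[Chapter 5]{Sal02} also give two-sided Gaussian bounds for its heat kernel.
\end{remark}

\begin{remark}
Jerison's programme also concerns log-concave densities and level sets of semilinear equations, which we do not treat. Near $\partial\Omega$ our constants depend on the eccentricity of $\Omega$ through $\alpha$, though not on the curvature of $\partial\Omega$.
\end{remark}

\section{Proofs}

Throughout, $r:=d_\Sigma(\cdot,p)$ and $V(t):=|B_t(p)|$. We identify points with their images in expressions such as $|x-p|$. Constants $C,c>0$ depend only on $n$ and $\alpha$ unless stated otherwise, and ``admissible'' means $\alpha$-admissible. Compact supports are allowed to meet $\partial\Sigma$.

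The Michael--Simon inequality \cite{MS73}, after cutting off near $\partial\Sigma$, bounds $\|f\|_{L^{n/(n-1)}}$ by a dimensional multiple of $\int_\Sigma(|\nabla f|+|Hf|)+\int_{\partial\Sigma}|f|$. If $f$ has compact support in an admissible ball, integrating $\dv(|f|\e^T)$ gives $\alpha\int_{\partial\Sigma}|f|\leq\int_\Sigma(|\nabla f|+|Hf|)$. Hence, when $|H|\leq1$,
\begin{equation}\label{eq:sob}
\|f\|_{L^{n/(n-1)}}\leq C\int_\Sigma\big(|\nabla f|+|f|\big),\qquad\|f\|^2_{L^{2n/(n-1)}}\leq C\int_\Sigma\big(|\nabla f|^2+f^2\big).
\end{equation}
The second inequality is the first applied to $f^2$. By approximation they extend to $BV$ and $W^{1,2}$ functions respectively.

Two auxiliary lemmas use the idea of \cite{Flo26}, whose computation goes back to \cite{Yau75}: run the monotonicity argument on intrinsic balls and keep the error term. Part (ii) of the next lemma is contained in \cite[Lemma 2.1]{Flo26}, and part (i) adapts it to a free boundary.

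\begin{lemma}[Intrinsic monotonicity]\label{lem:mon}
Let $B_R(p)$ be admissible.
\begin{enumerate}
\item[(i)] The function $t^{-\alpha/2}V(t)$ is nondecreasing on $(0,R]$.
\item[(ii)] If $H=0$ and $\partial\Sigma=\emptyset$, then for $0<t_1<t_2\leq R$,
$$\M_{t_2}(p)-\M_{t_1}(p)\geq\int_{B_{t_2}\setminus B_{t_1}}\frac{r-|x-p|}{r^{n+1}}\geq0.$$
In particular $\M_t(p)\geq\omega_n$, the volume of the unit ball of $\R^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $|\nabla r|=1$ a.e., the coarea formula shows that $V$ is absolutely continuous, with $V'(t)=\HH^{n-1}(\{r=t\})$ a.e. Let $Y=x-p-v$ with $v\in\R^{n+1}$. Then $\dv Y^T=n+Y\cdot\vec H$. Testing with Lipschitz functions of $r$ gives, for a.e. $t$ and every $v$,
$$nV(t)+\int_{B_t}Y\cdot\vec H=\int_{\{r=t\}}Y\cdot\nabla r+\int_{\partial\Sigma\cap B_t}Y\cdot\n.$$
For (i), take $v=t\e/\alpha$. Since $|x-p|\leq r$, we have $|Y|\leq2t/\alpha$ on $\{r\leq t\}$ and $Y\cdot\n\leq0$ on $\partial\Sigma\cap B_t$. Using $|H|t\leq\alpha/2$, we obtain $(n-1)V\leq2tV'/\alpha$.

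For (ii), take $v=0$. This gives $tV'-nV\geq\int_{\{r=t\}}(r-|x-p|)$, which we divide by $t^{n+1}$ and integrate.
\end{proof}

Let $D_s(p)$ be the connected component of $i^{-1}(\B_s(p))$ containing $p$. The following is the argument of \cite[Lemma 2.3]{Flo26}, combined with the pigeonhole principle.

\begin{lemma}[Extrinsic components lie in intrinsic balls]\label{lem:comp}
Suppose $H=0$, $\partial\Sigma=\emptyset$, $B_R(p)$ has compact closure, and $\M_R(p)\leq\Lambda$. There is $\kappa=\kappa(n,\Lambda)\in(0,1)$ such that $D_{\kappa s}(p)\subset B_s(p)$ for every $s\leq R$.
\end{lemma}
\begin{proof}
Let $t\leq s/3$, and suppose some $z$ has $r(z)=2t$ and $|z-p|\leq t$. Then $r-|x-p|\geq t/2$ on $B_{t/4}(z)\subset B_{3t}\setminus B_t$. Lemma \ref{lem:mon}(ii), applied at both $p$ and $z$, gives
$$\M_{3t}(p)-\M_t(p)\geq\frac{t/2}{(3t)^{n+1}}\,\omega_n(t/4)^n=:\delta(n).$$
Fix an integer $J>\Lambda/\delta$. The last inequality must fail for one of the radii $t=3^{-j}s$, $1\leq j\leq J$. For this $t$ we have $|x-p|>t$ on $\{r=2t\}$, so $D_t(p)\subset B_{2t}(p)$. Take $\kappa=3^{-J}$.
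\end{proof}

In the next three lemmas, $\Sigma$ is weakly stable and $B_8$ is admissible. Intrinsic monotonicity allows us to remove the volume constraint at a cost that is independent of the area.

\begin{lemma}[Removing the constraint]\label{lem:unconstrained}
Every Lipschitz $\varphi$ with compact support in $B_6$ satisfies
$$\int|A|^2\varphi^2\leq\int|\nabla\varphi|^2+C\int\varphi^2.$$
\end{lemma}
\begin{proof}
Put $t_j=8-2^{-j}$ and $a_j=V(t_j)/V(6)$ for $j\geq0$. These numbers are bounded and at least $1$. We claim that
\begin{equation}\label{eq:goodj}
4^ja_{j+1}\leq8a_j^2\qquad\mbox{for some }j.
\end{equation}
Otherwise $b_j:=2\cdot4^{-j}a_j$ would satisfy $b_0\geq2$ and $b_{j+1}>b_j^2$, and so would be unbounded.

Fix such a $j$. Let $\psi$ be the piecewise linear function of $r$ that vanishes for $r\leq6$ and $r\geq t_{j+1}$ and equals $1$ for $13/2\leq r\leq t_j$. Then $\int|\nabla\psi|^2\leq4^{j+1}V(t_{j+1})$. By Lemma \ref{lem:mon}(i),
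$$\int\psi\geq V(t_j)-V(13/2)\geq\big(1-(13/14)^{\alpha/2}\big)V(t_j).$$
Thus \eqref{eq:goodj} gives $\int|\nabla\psi|^2\leq C(\int\psi)^2/V(6)$. Apply \eqref{eq:stab} to $\varphi-(\int\varphi/\int\psi)\psi$. Since $\varphi$ and $\psi$ have disjoint supports,
$$\int|A|^2\varphi^2\leq\int|\nabla\varphi|^2+\frac{C}{V(6)}\Big(\int\varphi\Big)^2,$$
and Cauchy--Schwarz finishes the proof.
\end{proof}

For open $U\subset\Sigma$, let $\X(U)$ be the space of smooth vector fields on $\Sigma$ that have compact support in $U$ and are tangent to $\partial\Sigma$. Its closure $\overline\X(U)$ in $W^{1,2}$ contains every $W^{1,2}$ field with compact support in $U$ and tangential trace. As in \cite{SY76,CSZ97}, we now combine stability with Bochner's formula.

\begin{lemma}[Gaffney inequality]\label{lem:gaffney}
Every $Z\in\overline\X(B_6)$ satisfies
$$\int|\nabla Z|^2\leq C\int\big((\dv Z)^2+|dZ^\flat|^2+|Z|^2\big).$$
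\end{lemma}
\begin{proof}
We may assume $Z\in\X(B_6)$. We have
$$\dv\big(\nabla_ZZ-(\dv Z)Z\big)=|\nabla Z|^2-|dZ^\flat|^2-(\dv Z)^2+\Ric(Z,Z).$$
The flux of this field through $\partial\Sigma$ is $\nabla_ZZ\cdot\n=-Z\cdot\nabla_Z\n$, which is nonpositive because $\Omega$ is convex.

Each principal curvature $\lambda$ obeys $(\lambda-H/n)^2\leq\frac{n-1}{n}|A|^2$. By the Gauss equation, the eigenvalues of $\Ric$ are the numbers $H\lambda-\lambda^2$. Since $|H|\leq1$, it follows that $\Ric\geq-\gamma|A|^2-C$ with $\gamma=1-\frac1{2n}$. Lemma \ref{lem:unconstrained} with $\varphi=|Z|$ then gives
$$-\int\Ric(Z,Z)\leq\gamma\int|\nabla Z|^2+C\int|Z|^2.$$
Integrate the identity and absorb the gradient term, using $\gamma<1$.
\end{proof}

The central step replaces a set of small perimeter by a nearby set of much smaller perimeter. We smooth its indicator function, as in Ledoux's proof of Buser's inequality \cite{Led94}, and then take a level set, as in the thresholding scheme of \cite{MBO92}. Ledoux uses a pointwise gradient bound. Here Lemma \ref{lem:gaffney} and a truncation take its place.

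\begin{lemma}[Improvement of perimeter]\label{lem:improve}
Let $5\leq\rho-s<\rho\leq6$, and suppose $P:=P(E;B_\rho)<\infty$. Then there is $E'\subset B_\rho$ such that
$$|(E\triangle E')\cap B_\rho|\leq CP\qquad\mbox{and}\qquad P(E';B_{\rho-s})\leq Cs^{-2}P^{1+\frac1{2n}}.$$
\end{lemma}
\begin{proof}
\textit{Step 1: Smoothing.} Put $B=B_\rho$, $\sigma=\rho-r$ and $f=\mathbf 1_E$. Let $\mathcal W$ be the Hilbert space of functions $v\in W^{1,2}_{\rm loc}(B)$ with $v,\sigma\nabla v\in L^2(B)$. Let $u\in\mathcal W$ attain
$$\En:=\min_{v\in\mathcal W}\int_B\sigma^2|\nabla v|^2+(v-f)^2.$$
By truncation $0\leq u\leq1$. Moreover,
\begin{equation}\label{eq:EL}
\int_B\sigma^2\nabla u\cdot\nabla v+(u-f)v=0\qquad\mbox{for all }v\in\mathcal W.
\end{equation}
The coefficient $\sigma^2$ is Lipschitz and positive in $B$. Hence $u\in W^{2,2}_{\rm loc}(B)$ up to $\partial\Sigma$, where $\partial_\n u=0$. The field $X:=\sigma^2\nabla u$ satisfies $\dv X=u-f$, and taking $v=u$ in \eqref{eq:EL} gives
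\begin{equation}\label{eq:energy}
\En=-\int_Bf(u-f)=-\int_{E\cap B}\dv X.
\end{equation}

For $\tau>0$ let $Z_\tau=(\sigma-\tau)_+^2\nabla u\in\overline\X(B)$. Since $\sigma^2\Delta u=u-f-2\sigma\nabla\sigma\cdot\nabla u$ and $\sigma\leq6$,
$$|\dv Z_\tau|+|dZ_\tau^\flat|+|Z_\tau|\leq C\big(|u-f|+\sigma|\nabla u|\big).$$
Lemma \ref{lem:gaffney} therefore gives $\|Z_\tau\|_{W^{1,2}}^2\leq C\En$. As $\tau\to0$ we have $Z_\tau\to X$ in $L^2$, so by weak compactness
\begin{equation}\label{eq:X}
X\in\overline\X(B)\qquad\mbox{and}\qquad\int_B|X|^2+|\nabla X|^2\leq C\En.
\end{equation}

\textit{Step 2: $\En\leq CP$.} Given $Z\in\X(B)$ and $L>0$, put $g=(1+|Z|^2/L^2)^{-1/2}$. Then $gZ\in\X(B)$ and $|gZ|\leq L$, so the Gauss--Green formula gives $|\int_E\dv(gZ)|\leq LP$. Also $1-g\leq|Z|/L$ and $|\nabla g|\leq|\nabla Z|/L$. Consequently
$$\Big|\int_E\dv Z\Big|\leq LP+\frac{\sqrt n+1}{L}\int_B|Z||\nabla Z|.$$
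By \eqref{eq:X} we may let $Z\to X$ in $W^{1,2}$. Then \eqref{eq:energy} and \eqref{eq:X} yield $\En\leq LP+C\En/L$. Choosing $L=2C$ proves the claim.

\textit{Step 3: Thresholding.} The set $T=\{1/4<u<3/4\}$ has $|T|\leq16\En$, because $|u-f|>1/4$ there. By H\"older's inequality, \eqref{eq:sob} and \eqref{eq:X},
$$\int_T|X|\leq|T|^{\frac{n+1}{2n}}\|X\|_{L^{2n/(n-1)}}\leq C\En^{1+\frac1{2n}}.$$
Since $\sigma\geq s$ on $B_{\rho-s}$, the coarea formula provides $t\in(1/4,3/4)$ such that $E':=\{u>t\}$ satisfies
$$P(E';B_{\rho-s})\leq2\int_{T\cap B_{\rho-s}}|\nabla u|\leq Cs^{-2}\En^{1+\frac1{2n}}.$$
Finally, $|u-f|\geq1/4$ on $(E\triangle E')\cap B$, so this set has measure at most $16\En$. Both assertions now follow from Step 2.
\end{proof}

An iteration of De Giorgi type gives the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Rescale so that $R=8$, and put $P=P(E;B_8)$. Let $\eps=\eps(n,\alpha)>0$ be small. If $P\geq\eps$, then \eqref{eq:iso} is immediate, since its left side is at most $8^{n-1}$. So assume $P<\eps$.

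Set $\rho_j=5+2^{-j}$ and $E_0=E$. Lemma \ref{lem:improve} produces sets $E_j$ for which $P_j:=P(E_j;B_{\rho_j})$ satisfies
$$P_{j+1}\leq C_04^jP_j^{1+\frac1{2n}},\qquad|(E_j\triangle E_{j+1})\cap B_5|\leq CP_j.$$
Let $b=4^{2n}$, and choose $\eps$ with $C_0\eps^{1/(2n)}\leq1/b$. Induction gives $P_j\leq b^{-j}P$. Hence $E_j$ converges in $L^1(B_5)$ to a set $E_\infty$ with
$$P(E_\infty;B_5)=0\qquad\mbox{and}\qquad|(E\triangle E_\infty)\cap B_5|\leq CP.$$
Since $B_5\setminus\partial\Sigma$ is connected, $E_\infty$ has either zero or full measure in $B_5$. Replacing $E$ by its complement if necessary, we obtain $|E\cap B_5|\leq CP$. Now \eqref{eq:sob}, applied to $\min\{1,(5-r)_+\}\mathbf 1_E$, gives
$$|E\cap B_4|^{\frac{n-1}{n}}\leq C\big(P+|E\cap B_5|\big)\leq CP.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BG}]
Let $a$ be a median of $f$ on $B_{R/2}$. For $t>0$, the set $E_t=\{f>a+t\}$ fills at most half of $B_{R/2}$, and $|E_t\cap B_{R/2}|\leq\Lambda\min\{|E_t\cap B_{R/2}|,R^n\}$. Minkowski's inequality, \eqref{eq:iso} and the coarea formula give
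$$\|(f-a)_+\|_{L^{n/(n-1)}(B_{R/2})}\leq\int_0^\infty|E_t\cap B_{R/2}|^{\frac{n-1}{n}}\,dt\leq C\Lambda^{\frac{n-1}{n}}\int_{B_R}|\nabla f|.$$
The same holds for $(a-f)_+$, which proves \eqref{eq:NS}.

For \eqref{eq:harnack}, it suffices to prove the estimate on $B_{R/8}$. Indeed, we can then apply it in the balls $B_{R/2}(y)$, for a bounded number of points $y$ along a path of length less than $R/2$ from $p$. Rescale so that $R=8$, and normalise $u$ so that $\log u$ has median $0$ on $B_2$. Let $w$ be either $\log u$ or $-\log u$. We must show $w\leq C\Lambda$ on $B_1$.

\textit{Step 1: A weak estimate.} We have $\Delta w=\mp|\nabla w|^2$ and $\partial_\n w=0$. Let $G$ be a positive Lipschitz function of $w$ with $|G'|\leq G/2$, and let $\varphi$ be a cutoff. Testing with $\varphi^2G$ gives
\begin{equation}\label{eq:cacc}
\int\varphi^2G|\nabla w|^2\leq16\int G|\nabla\varphi|^2.
\end{equation}
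With $G=1$ and Cauchy--Schwarz, this yields $\int_{B_4}|\nabla w|\leq C\Lambda$. Let $v(t)=|\{w>t\}\cap B_2|$. By \eqref{eq:iso}, $\min\{v(t),1\}\leq CP(\{w>t\};B_4)$ for $t>0$. Integrating over $(0,t)$, and using that $v$ is nonincreasing, we find
\begin{equation}\label{eq:weak}
v(t)\leq C\Lambda/t\qquad\mbox{for }t>C\Lambda.
\end{equation}

\textit{Step 2: Exponential integrability.} Put $\chi=\frac n{n-1}$, $G_k=\min\{1,e^{(w-k)/2}\}$ and $I(k,t)=\int_{B_t}G_k$. Let $1\leq t-s<t\leq2$. Applying \eqref{eq:sob} to $\varphi G_k^{1/2}$ and using \eqref{eq:cacc} gives $\int_{B_{t-s}}G_k^\chi\leq Cs^{-4}I(k,t)^\chi$. For $\ell>0$ we have $G_{k+\ell}\leq G_k^\chi+e^{-\ell/2}G_k$, and therefore
\begin{equation}\label{eq:iter}
I(k+\ell,t-s)\leq Cs^{-4}I(k,t)^\chi+e^{-\ell/2}I(k,t).
\end{equation}
Let $\beta=(1+\chi)/2\in(1,3/2]$. For a small $\eps=\eps(n,\alpha)>0$, set
$$t_j=\tfrac32+2^{-j-1},\qquad\eps_j=\eps^{\beta^j},\qquad k_j=k_0+4\log(\eps/\eps_j).$$
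By \eqref{eq:weak}, we can choose $k_0\leq C(\eps)\Lambda$ so that
$$I(k_0,2)\leq v(k_0/2)+|B_2|e^{-k_0/4}\leq\eps.$$
Note that $e^{-(k_{j+1}-k_j)/2}=\eps_j^{\chi-1}$. So if $I(k_j,t_j)\leq\eps_j$, then \eqref{eq:iter} gives $I(k_{j+1},t_{j+1})\leq C16^j\eps_j^\chi$. This is at most $\eps_{j+1}$ for every $j$ once $\eps$ is small, because $\chi>\beta>1$. By induction, $|\{w>k_j\}\cap B_{3/2}|\leq\eps_j$ for all $j$. Hence $h:=(e^{w-k_0}-1)_+$ satisfies
$$\int_{B_{3/2}}h^{1/12}\leq\sum_j\eps_j\eps_{j+1}^{-1/3}\leq\sum_j\eps_j^{1/2}\leq C.$$

Both $u$ and $1/u$ are subharmonic with vanishing conormal derivative, so $h$ is a subsolution of the Neumann problem. Moser's local maximum principle, which uses only \eqref{eq:sob}, gives $\sup_{B_1}h^{1/12}\leq C\int_{B_{3/2}}h^{1/12}\leq C$. Thus $w\leq k_0+C\leq C\Lambda$ on $B_1$.
\end{proof}

For Theorem \ref{thm:chordarc} we use two published results.
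\begin{itemize}
\item \cite{SS81}: A sequence of properly embedded, two-sided, stable minimal hypersurfaces in a ball, with bounded areas, subconverges to a stationary integral varifold. Its support is $N\cup S$, where $N$ is a smooth embedded hypersurface and $S$ is relatively closed, of dimension at most $n-7$ (empty if $n\leq6$). Away from $S$ the convergence is smooth, with finite multiplicity.
\item \cite[Theorem 1.1]{Wic14}, extending \cite{Ilm96}: If the supports of two stationary integral $n$-varifolds in an open subset of $\R^{n+1}$ meet in an $\HH^{n-1}$-null set, then they are disjoint.
\end{itemize}
Step 1 below is a multiplicity one statement of the kind proved in \cite{Wan24}. Here it is deduced from \eqref{eq:NS}.

\begin{proof}[Proof of Theorem \ref{thm:chordarc}]
Suppose the theorem fails. After scaling and translating, there are hypersurfaces $\Sigma_k$ and points $x_k,y_k\in B_{R_k/k}(p_k)$ with
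$$d_{\Sigma_k}(x_k,y_k)=1,\qquad x_k=0,\qquad|y_k|\leq1/k.$$
Then $R_k\geq k/2$, and the balls of radius $R_k/2$ about $x_k$ and $y_k$ have density at most $2^n\Lambda$. Let $\kappa=\kappa(n,2^n\Lambda)$ be given by Lemma \ref{lem:comp}. For large $k$, the component $M_k:=D_5(x_k)$ lies in $B_{5/\kappa}(x_k)$. It is therefore properly embedded in $\B_5=\B_5(0)$, with uniformly bounded area.

Pass to a limit with support $N\cup S$ as above. Put $U_k=B_2(x_k)\subset M_k$. We may assume that the area measures of $U_k$ converge to a measure $\mu$. It is supported in $\overline{\B_2}$, and $\mu(S)=0$.

\textit{Step 1: $\mu\leq\HH^n|_N$.} Otherwise there is a small ball $W\subset\B_3$, centred on $N$ and with closure disjoint from $S$, such that $\mu(W)>\HH^n(N\cap W)$ and $M_k\cap W$ consists of sheets converging smoothly to the disc $N\cap W$. Along a subsequence, two different sheets then meet $U_k\cap W$ in sets of area at least some $a>0$.

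Let $N'$ be the component of $N$ containing $N\cap W$. Since $\HH^{n-1}(S)=0$, the set $\B_5\setminus S$ is simply connected. As $N'$ is closed in this set, it is two-sided. Over any compact connected part of $N'$, the sheets of $M_k$ are therefore globally ordered normal graphs for large $k$.

Fix $\eps>0$. By $\HH^{n-1}(S)=0$ and the extrinsic monotonicity formula, there is a Lipschitz function $\zeta:\R^{n+1}\to[0,1]$ that vanishes near $S\cap\overline{\B_4}$, equals $1$ on $W$, and satisfies $\int_{M_k\cap\B_4}|\nabla\zeta|\leq\eps$. Choose a connected open set $N''\Subset N'$ containing the compact set $N'\cap\spt\zeta\cap\overline{\B_4}$.

Extend one of the two sheets over $N''$. Let $f_k=\zeta$ on this sheet and $f_k=0$ elsewhere. For large $k$ the edge of the sheet avoids $\spt\zeta\cap\overline{\B_4}$, so $f_k$ is Lipschitz on $B_4(x_k)$, with $\int_{B_4(x_k)}|\nabla f_k|\leq\eps$. On $U_k$ it takes each of the values $0$ and $1$ on a set of area at least $a$. Thus \eqref{eq:NS} gives $a^{(n-1)/n}\leq C(n,\Lambda)\eps$, which is false for small $\eps$.

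\textit{Step 2.} By Lemma \ref{lem:comp}, $D_{\kappa/2}(x_k)\subset B_{1/2}(x_k)$ and $D_{\kappa/2}(y_k)\subset B_{1/2}(y_k)$. These are disjoint subsets of $U_k$, and for large $k$ their intersections with $\B_{\kappa/4}$ are properly embedded there. They subconverge to stationary integral varifolds $V'$ and $V''$ in $\B_{\kappa/4}$. By monotonicity, both supports contain $0$.

Step 1 gives $\|V'\|+\|V''\|\leq\HH^n|_N$. Each of $V'$ and $V''$ has density at least one at every point of its support, so their supports cannot meet at a point of $N$. They therefore meet only in $S$. By \cite{Wic14} they are disjoint, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Rescale so that $R=8$. Cover $S$ by finitely many balls $\B_{s_l}(z_l)$ with $z_l\in S$, $s_l\leq\eps$ and $\sum s_l^{n-4}\leq\eps$. Choose a Lipschitz function $\zeta:\R^{n+1}\to[0,1]$ that vanishes on these balls, equals $1$ outside the doubled balls, and satisfies $|\nabla\zeta|^2\leq\sum s_l^{-2}\mathbf 1_{\B_{2s_l}(z_l)}$. As $\eps\to0$, we have $\zeta\to1$ a.e. on $B_8$ and $\int_{B_8}|\nabla\zeta|^2\to0$.

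Multiplying test functions by $\zeta$ makes their supports compact. Letting $\eps\to0$ then justifies Lemma \ref{lem:mon}(i), the use of $\psi$ in Lemma \ref{lem:unconstrained}, and \eqref{eq:sob} for bounded functions. It also justifies \eqref{eq:cacc} and Moser's iteration when $u$ is bounded above and away from zero. The latter can be arranged by adding a small constant to $u$. Lemma \ref{lem:gaffney} needs no change.

The only remaining point is \eqref{eq:X}, where the field $\nabla u$ need not be bounded. Test \eqref{eq:EL} with $\eta^2u$, where $\eta$ is a cutoff between $\B_{2s_l}(z_l)$ and $\B_{4s_l}(z_l)$. Since $0\leq u\leq1$,
$$\int_{B\cap i^{-1}(\B_{2s_l}(z_l))}\sigma^2|\nabla u|^2\leq C\int_B\big(|\nabla\eta|^2+\eta^2\big)\leq CKs_l^{n-2}.$$
Summing over $l$ gives $\int_B\sigma^2|\nabla\zeta|^2|\nabla u|^2\leq CK\eps$. Lemma \ref{lem:gaffney}, applied to $\zeta Z_\tau$, now yields $\|\zeta Z_\tau\|^2_{W^{1,2}}\leq C\En+CK\eps$. Sending $\eps,\tau\to0$ proves \eqref{eq:X}, with a constant independent of $K$. The rest of the proofs is unchanged.
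\end{proof}

\begin{remark}[Optimality]\label{rmk:sharp}
We use smooth versions of the multiply covered cones considered in \cite{EM24}. Let $n\geq8$, and write $x=(\varrho e^{\mathrm i\vartheta},y)\in\R^2\times\R^{n-1}$. The cone $\{(n-1)\varrho^2=|x|^2\}$ is area-minimising \cite{Law72}. By \cite{HS85}, the side $\{(n-1)\varrho^2>|x|^2\}$ contains a smooth, complete, $O(2)\times O(n-1)$-invariant minimal hypersurface. It is asymptotic to the cone, and $x\cdot\nu$ is a positive Jacobi field on it.

Let $\Sigma_m$ be its $m$-fold cover, with $\vartheta\in\R/2\pi m\mathbb Z$. The Jacobi field lifts, so $\Sigma_m$ is stable. Let $p$ be the point with $y=0$ and $\vartheta=0$. Travelling along the circle $\{y=0\}$ and then along a profile curve shows that $r(x)/|x|\to1$ at infinity. Hence $\M_R(p)$ increases to $\Lambda=c(n)m$. We take $m$ large, and then $R$ large depending on $m$.

By symmetry, $E=\{0<\vartheta<\pi m\}$ bisects $B_{R/2}$, while $P(E;B_R)\leq C(n)R^{n-1}$. So $R^n$ cannot be dropped from \eqref{eq:iso}. Approximating $\mathbf 1_E$ by Lipschitz functions shows that the power of $\Lambda$ in \eqref{eq:NS} cannot be lowered.

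For \eqref{eq:harnack}, let $\Psi=|x|^{-1}\cosh((\vartheta-\pi m)/2)$ for $0\leq\vartheta\leq2\pi m$. On $\Sigma_m$ we have
$$\Delta|x|^{-1}\leq-(n-3)|x|^{-3},\qquad\Delta\vartheta=0,\qquad\nabla\vartheta\cdot\nabla|x|=0,\qquad|\nabla\vartheta|^2\leq(n-1)|x|^{-2}.$$
The corner of $\Psi$ at $\vartheta=0$ is concave, so $\Psi$ is superharmonic. Let $u$ be harmonic in $\{|x|<2R\}\supset B_R$, with boundary values $\Psi$. Take $q_0,q_1\in B_{R/2}$ with $|x|=R/4$ and with $\vartheta=0$ and $\vartheta=\pi m$ respectively. Then $u(q_1)\leq\Psi(q_1)=4/R$.

After rescaling by $1/R$, the region $\{|\vartheta|<1,\ R/8<|x|<2R\}$ converges smoothly to a piece of the cone that does not depend on $m$. The harmonic measure of its outer boundary, seen from $q_0$, is thus at least $c(n)$. This gives $u(q_0)\geq c(n)e^{\pi m/2}/R$, and so $u(q_0)/u(q_1)\geq e^{c\Lambda}$.
\end{remark}

\end{document}
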